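\documentclass{article}
\title{Faithfulness of modules for Kac--Moody algebras of indefinite type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\usepackage{amsmath, amsthm, amssymb, amsfonts, mathtools, hyperref}
\theoremstyle{definition}
\newtheorem{mydef}{Definition}[subsection]

\theoremstyle{plain}
\newtheorem{mythm}[mydef]{Theorem}
\newtheorem{mylem}[mydef]{Lemma}
\newtheorem{mycor}[mydef]{Corollary}
\newtheorem{myprop}[mydef]{Proposition}
\newtheorem{Theorem}{Theorem}

\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\hgt}{ht}

\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\cc}{\mathfrak{c}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\pair}[2]{\langle #1, #2^{\lor} \rangle}

\begin{document}

\maketitle

\begin{abstract}
\noindent We determine all two-sided ideals in the enveloping algebra of a Kac--Moody algebra of indefinite type in characteristic $0$, without assuming symmetrisability. When the Cartan matrix is invertible, the augmentation ideal is the only proper non-zero ideal, so every non-trivial module is faithful. We deduce Duflo's theorem for Kac--Moody algebras of indefinite type, and we also classify the Poisson prime ideals of their symmetric algebras.
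\end{abstract}

\section{Introduction}

\subsection{Motivation and main results}

The two-sided ideals of an enveloping algebra $U(\g)$ are the annihilators of the representations of $\g$, so describing them is a first step towards describing the representations. For a complex semisimple Lie algebra this is a classical subject. One of its foundations is Duflo's theorem \cite{Duflo} that every primitive ideal is the annihilator of a simple highest-weight module.

In infinite dimensions much less is known, and the known results indicate that ideals are rare. Chari \cite{Chari} showed that for an infinite-dimensional symmetrisable Kac--Moody algebra with indecomposable Cartan matrix, the annihilator of a Verma module is generated by central elements. Biswal and Sierra \cite{BiswalSierra} studied arbitrary ideals in affine type. They proved that the enveloping algebra becomes simple at any non-zero level, and that its proper quotients at level zero have polynomial growth. There are related results for the Witt and Virasoro algebras \cite{IyuduSierra} and for locally simple Lie algebras \cite{PenkovPetukhov}.

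This paper treats Kac--Moody algebras of indefinite type, such as $E_{10}$ and the hyperbolic algebras of rank $2$. They have exponential growth and no loop realisation. To our knowledge their two-sided ideals have not been determined in any example, and Chari's theorem is the strongest result available.

Let $A$ be an indecomposable generalised Cartan matrix of indefinite type. Let $\g(A)$ be its Kac--Moody algebra over a field $k$ of characteristic $0$, with derived subalgebra $\g'$ and centre $\cc \subseteq \g'$. Let $\g$ be any subalgebra with $\g' \subseteq \g \subseteq \g(A)$. For a linear map $\chi : \cc \to k$ we write
$$
U_{\chi} = U(\g)/(c - \chi(c) \mid c \in \cc).
$$
The following two questions are modelled on those which Ardakov and Wadsley \cite{verma} ask for Iwasawa algebras.

\medskip

\noindent \emph{Question A}: for $k = \mathbb{C}$, does Duflo's theorem hold for $U(\g(A))$?

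\medskip

\noindent \emph{Question B}: if $\g'$ acts non-trivially on a $U_{\chi}$-module, must the module be faithful?

\medskip

\noindent Chari's theorem answers Question B for Verma modules when $A$ is symmetrisable. We answer it for all modules and all $A$ of indefinite type.

\begin{Theorem}
\label{theorem1}
Every non-zero two-sided ideal of $U_{\chi}$ contains the image of $\g'$. Consequently every $U_{\chi}$-module on which $\g'$ acts non-trivially is faithful, and $U_{\chi}$ is a simple ring when $\chi \neq 0$.
\end{Theorem}

\noindent In particular, if $\det A \neq 0$ then $U(\g(A))$ has exactly three two-sided ideals: zero, the augmentation ideal and the whole ring. The same holds for $U(\g'/\cc)$ whatever the determinant. Theorem \ref{theorem1} would be false in affine type, because of the loop modules at level zero.

Letting $\chi$ vary, we obtain a description of all the ideals of $U(\g)$.

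\begin{Theorem}
\label{theorem2}
Write $\fa = \g' U(\g)$. For each two-sided ideal $I$ of $U(\g)$ there is a unique ideal $J$ of the polynomial ring $U(\cc)$ such that
$$
J\fa \subseteq I \subseteq J U(\g).
$$
The two-sided ideals of $U(\g)$ satisfy the ascending chain condition. The prime ideals are the ideals $\fp U(\g)$ with $\fp \subset U(\cc)$ prime, together with the preimages of the prime ideals of the polynomial ring $U(\g/\g')$.
\end{Theorem}

\noindent Question A also has a positive answer, see Corollary \ref{duflo}. Finally, the same proof applies to the symmetric algebra with its usual Poisson bracket.

\begin{Theorem}
\label{theorem3}
Every Poisson prime ideal of $S(\g)$ either contains $\g'$ or is generated by a prime ideal of $S(\cc)$.
\end{Theorem}

\subsection{Acknowledgements}

The method has some resemblance to Mann's proof that generalised Verma modules are faithful for Iwasawa algebras \cite[\S\S 5--6]{Mann}, which in turn builds on \cite{verma}. Mann first reduces the problem to a Levi subalgebra. The negative simple root vectors outside the Levi subalgebra commute with its positive root vectors, so their powers produce infinite strings of highest weights. An element of the annihilator vanishes along these strings. A density argument then separates its Cartan variables from the others, and this allows an induction.

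An element of $U(\g)$ need not lie in the enveloping algebra of any proper Levi subalgebra. In indefinite type, however, a sufficiently distant real root vector can play a role like that of Mann's simple root vectors. Commutation between distant real root groups is familiar from the theory of Kac--Moody groups, see for instance \cite{CapraceRemy}. We need a version which includes imaginary roots, and we prove it directly. The proof of Proposition \ref{transversal} begins with the usual first-order argument for general position.

\subsection{Set-up}

Throughout, $k$, $A$, $\g$ and $\chi$ are as above. The algebra $\g(A) = \n^{-} \oplus \h \oplus \n^{+}$ is the one defined in \cite[\S 1.3]{Kac}, so no non-zero ideal meets $\h$ trivially. It is defined over $\mathbb{Q}$, and we take it over $k$.

We write $\Phi$ for the set of roots, $\alpha_{1},\dots,\alpha_{r}$ for the simple roots, $Q$ for the root lattice, $\hgt$ for the height and $W$ for the Weyl group. The Chevalley generators are $e_{i}, f_{i}$, and $h_{i} = \alpha_{i}^{\lor} = [e_{i},f_{i}]$. A \emph{real root vector} is a non-zero element of $\g_{\beta}$ for a real root $\beta$.

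Let $B$ denote either $U_{\chi}$ or $S_{\chi} = S(\g)/(c - \chi(c) \mid c \in \cc)$. In both cases $\g$ acts on $B$ by derivations through the adjoint action, which we write as $[x,u]$.

\begin{mydef}
A subspace $I \subseteq B$ is \emph{stable} if $[\g',I] \subseteq I$. It is \emph{saturated} if $xu \in I$ implies $u \in I$, for every real root vector $x$ and every $u \in B$.
\end{mydef}

\noindent Theorems \ref{theorem1}, \ref{theorem2} and \ref{theorem3} will all be deduced from the following statement.

\begin{mythm}
\label{mainthm}
Every non-zero stable saturated subspace $I$ of $B$ contains $1$.
\end{mythm}

\noindent The proof is an induction on height, arranged as follows.

\begin{itemize}
\item In \S \ref{distantsection} we construct a sequence of real roots $\beta_{n}$ which divides $\Phi$ into two halves. Each root vector from the first half commutes with $\g_{\beta_{n}}$ for all large $n$. Let $\m$ be the part of $\n^{+}$ belonging to this half.

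\item In \S \ref{reductionsection} we show that, for a suitable sequence, $I$ meets the subalgebra of $B$ generated by $\m$.

\item If $a$ lies in this subalgebra, then $[f_{i},a]$ has smaller height but may involve variables outside $\m$. It is linear in these variables. In \S \ref{densitysection} we use a density argument, along the one-parameter subgroup attached to $\beta_{n}$, to separate off one of their coefficients.

\item This gives an element of $I$ of smaller height in the same subalgebra. We complete the induction in \S \ref{proofsection} and give the applications in \S \ref{applicationsection}.
\end{itemize}

\section{Background}

\subsection{Preliminaries about Kac--Moody algebras}

Let $G$ be the group of automorphisms of $\g(A)$ generated by all $\exp(c \ad e_{i})$ and $\exp(c \ad f_{i})$ with $c \in k$. It preserves $\g$ and fixes $\cc$ pointwise, so it acts on $B$ by algebra automorphisms. Define
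$$
Q_{0} = \{ \mu \in Q \mid \pair{\mu}{\alpha_{i}} = 0 \text{ for all } i \}, \qquad \overline{Q} = Q/Q_{0}.
$$
The spaces $\g$ and $B$ are graded by $Q$, and hence by $\overline{Q}$. The $\overline{Q}$-grading is the simultaneous eigenspace decomposition for the operators $\ad h_{i}$.

\begin{myprop}
\label{facts}
\begin{enumerate}
\item Every ideal of $\g(A)$ contains $\g'$ or is contained in $\cc$.

\item If $x \in \n^{+}$ and $[f_{i},x] = 0$ for all $i$, then $x = 0$.

\item For a real root $\beta$, the spaces $\g_{\pm \beta}$ are one-dimensional. They generate a copy of $\mathfrak{sl}_{2}$, over which $\g(A)$ is a sum of finite-dimensional modules. The map $\beta \mapsto \beta^{\lor}$ is injective and $W$-equivariant, and for $\beta$ positive $\beta^{\lor}$ lies in $\sum \mathbb{N}_{0} \alpha_{i}^{\lor}$. Each $w \in W$ is induced by an element of $G$.

\item There are infinitely many real roots. Each $w \in W$ changes the sign of only finitely many roots, and preserves the set of positive imaginary roots.

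\item There is a positive imaginary root $\theta$ with $\pair{\theta}{\alpha_{i}} < 0$ for all $i$, and $m\theta$ is a root for all $m \geq 1$.

\item No root lies in $Q_{0}$.
\end{enumerate}
\end{myprop}

\begin{proof}
All references are to \cite{Kac}. Part 1 is Proposition 1.7(b) and part 2 is Lemma 1.5. For part 3 see \S\S 3.6, 3.8 and 5.1, and for part 4 see Proposition 4.9, Lemma 3.7 and Proposition 5.2. Part 5 is Theorem 5.6(c) with Proposition 5.5. Part 6 follows from Theorem 4.3, which says that in indefinite type $Av \geq 0$ and $v \geq 0$ force $v = 0$.
\end{proof}

\noindent We fix $\theta$ as in part 5. Parts 5 and 6 are the two places where indefinite type differs from affine type.

\begin{mylem}
\label{rootlem}
Suppose $\beta$ is a real root.
\begin{enumerate}
\item If $\alpha$ is a real root, then $\pair{\alpha}{\beta} = 0$ if and only if $\pair{\beta}{\alpha} = 0$.
\item If $\mu$ is a root and $\mu - \beta \in Q_{0}$, then $\mu = \beta$.
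\end{enumerate}
\end{mylem}

\begin{proof}
The conditions in part 1 say that $s_{\beta}$ fixes $\alpha$ and $\alpha^{\lor}$ respectively, so they are equivalent by Proposition \ref{facts}(3). In part 2 we have $\pair{\mu}{\beta} = 2 > 0$, so $\mu - \beta \in \Phi \cup \{0\}$ by $\mathfrak{sl}_{2}$-theory. Now use Proposition \ref{facts}(6).
\end{proof}

\subsection{The adjoint action}

Let $\sigma : S(\g) \to B$ be the symmetrisation map followed by the quotient map if $B = U_{\chi}$, and the quotient map if $B = S_{\chi}$. It commutes with the actions of $\g$ and $G$. By the PBW theorem, $\sigma$ restricts to a bijection $S(\g_{0}) \to B$ for any vector space complement $\g_{0}$ to $\cc$ in $\g$.

\begin{mydef}
For a subspace $V \subseteq \g$ with $V \cap \cc = 0$, we write $B(V) = \sigma(S(V))$.
\end{mydef}

\noindent Thus $\sigma : S(V) \to B(V)$ is a bijection, and $g(B(V)) = B(gV)$ for $g \in G$. If $V$ is a Lie subalgebra, then $B(V)$ is the subalgebra of $B$ that it generates. The \emph{height} of a non-zero element of $\n^{+}$ or of $B(\n^{+})$ is the largest height of its non-zero $Q$-homogeneous components.

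The density statement that we need is elementary.

\begin{mylem}
\label{densitylem}
Suppose $I$ is a subspace of a $k$-vector space $X$, and $u_{0},\dots,u_{m} \in X$. If $\sum_{j} c^{j} u_{j} \in I$ for all $c \in \mathbb{N}_{0}$, then every $u_{j}$ lies in $I$.
\end{mylem}

\begin{proof}
Any linear form vanishing on $I$ turns the sum into a polynomial in $c$ with infinitely many zeros.
\end{proof}

\begin{mylem}
\label{stablelem}
\begin{enumerate}
\item A subspace of $\g$ or of $B$ is preserved by $\ad \g'$ if and only if it is preserved by $G$. Such a subspace is $\overline{Q}$-graded.
\item If such a subspace of $\g$ contains a non-zero root vector, then it contains $\g'$.
\end{enumerate}
\end{mylem}

\begin{proof}
The $e_{i}$ and $f_{i}$ generate $\g'$ and act locally nilpotently, so the equivalence follows from Lemma \ref{densitylem}. The subspace is graded because it is preserved by each $\ad h_{i}$. For part 2, the ideal of $\g'$ generated by a root vector is $Q$-graded, so it is an ideal of $\g(A) = \g' + \h$. It is not central, so Proposition \ref{facts}(1) applies.
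\end{proof}

\begin{mylem}
\label{invariantlem}
If $a \in B(\n^{+})$ and $[f_{i},a] = 0$ for all $i$, then $a \in k$.
\end{mylem}

\begin{proof}
Write $a = \sigma(F)$ with $F \in S(\n^{+})$. Then $[f_{i},F]$ lies in $S(\n^{+} \oplus kh_{i})$, on which $\sigma$ is injective, so $[f_{i},F] = 0$.

Let $V \subseteq \n^{+}$ be the smallest subspace of $\g$ with $F \in S(V)$. Since $\exp(c \ad f_{i})$ fixes $F$, it preserves $V$. Hence $[f_{i},V] \subseteq V$ by Lemma \ref{densitylem}. If $V \neq 0$, then a non-zero element of $V$ of least height is killed by every $\ad f_{i}$, contrary to Proposition \ref{facts}(2). So $V = 0$.
\end{proof}

\section{Distant real roots}
\label{distantsection}

\subsection{Set-up}

\begin{mydef}
A sequence $(\beta_{n})$ of real roots is \emph{distant} if $\beta_{n}$ is negative for all large $n$, and the following hold for each $\mu \in Q \setminus Q_{0}$:
\begin{itemize}
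\item[(D1)] $\pair{\mu}{\beta_{n}}$ tends to $+\infty$ or to $-\infty$;
\item[(D2)] if it tends to $+\infty$, then $\mu + \beta_{n} \notin \Phi \cup \{0\}$ for all large $n$.
\end{itemize}
\end{mydef}

\noindent By (D1), a root occurs only finitely often in a distant sequence. So by Proposition \ref{facts}(4), if $(\beta_{n})$ is distant and $w \in W$, then $(w\beta_{n})$ is distant too. The aim of this section is the following result.

\begin{mythm}
\label{distantthm}
There exists a distant sequence.
\end{mythm}

\subsection{Hyperbolic pairs}

\begin{mydef}
A pair $(\alpha,\gamma)$ of real roots is \emph{hyperbolic} if $|\pair{\alpha}{\gamma} \pair{\gamma}{\alpha}| > 4$. It \emph{detects} $\mu \in Q$ if $\pair{\mu}{\alpha}$ and $\pair{\mu}{\gamma}$ are not both zero.
\end{mydef}

\begin{mylem}
\label{pairlem}
Suppose the hyperbolic pair $(\alpha,\gamma)$ detects $\mu$. Put $\delta_{m} = (s_{\alpha}s_{\gamma})^{m}\alpha$ and $N_{m} = \pair{\mu}{\delta_{m}}$. Then the $\delta_{m}$ are distinct, and:
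\begin{enumerate}
\item $|N_{m}| \to \infty$ as $m \to \infty$;
\item $\mu + \delta_{m} \notin \Phi \cup \{0\}$ for all sufficiently large $m$ with $N_{m} > 0$.
\end{enumerate}
\end{mylem}

\begin{proof}
Put $a = \pair{\gamma}{\alpha}$, $b = \pair{\alpha}{\gamma}$ and $\Pi = \mathbb{R}\alpha + \mathbb{R}\gamma$. Let $D$ be the group generated by $s_{\alpha}$ and $s_{\gamma}$. Since $ab \neq 4$, the space $\mathbb{R} \otimes Q$ is the direct sum of the plane $\Pi$ and the common kernel of $\alpha^{\lor}$ and $\gamma^{\lor}$. The projection $\pi$ onto $\Pi$ is defined over $\mathbb{Q}$ and commutes with $D$. By hypothesis $\pi\mu \neq 0$.

Define a symmetric bilinear form on $\Pi$ by
$$
(\alpha,\alpha) = 2, \qquad (\alpha,\gamma) = a, \qquad (\gamma,\gamma) = 2a/b.
$$
It is non-degenerate, and $s_{\alpha}, s_{\gamma}$ act as the orthogonal reflections in $\alpha, \gamma$. So it is $D$-invariant, and $N_{m} = (\pi\mu,\delta_{m})$.

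On $\Pi$ the element $s_{\alpha}s_{\gamma}$ has determinant $1$ and trace $ab - 2$, an integer of absolute value at least $3$. So its eigenvalues $\rho^{\pm 1}$ are real and irrational, with $|\rho| > 1$. The two eigenlines are isotropic and contain no non-zero rational vector. Therefore $\pi\mu$ and $\alpha$ both have non-zero components along each of them. It follows that the $\delta_{m}$ are distinct and that $N_{m} = C\rho^{m} + C'\rho^{-m}$ with $C \neq 0$. This proves part 1.

For part 2, only finitely many roots have bounded height, so we may assume $|\hgt \delta_{m}| > |\hgt \mu|$. Then $\nu = \mu + \delta_{m}$ is non-zero. Suppose that $\nu$ is a root and $N_{m} > 0$. Then $\nu$ has the same sign as $\delta_{m}$, whereas
$$
s_{\delta_{m}}\nu = \mu - (N_{m}+1)\delta_{m}
$$
has the opposite sign. Now $s_{\delta_{m}}$ is a product of copies of $s_{\alpha}$ and $s_{\gamma}$. Applying these one at a time, we find an element of $D\nu$ whose sign is changed by $s_{\alpha}$ or by $s_{\gamma}$. There are only finitely many such roots, so $(\pi\nu,\pi\nu)$ is bounded independently of $m$. On the other hand
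$$
(\pi\nu,\pi\nu) = (\pi\mu,\pi\mu) + 2N_{m} + 2.
$$
By part 1 this can happen for only finitely many $m$.
\end{proof}

\begin{mylem}
\label{detectlem}
For each non-empty finite subset $T \subset Q \setminus Q_{0}$, some hyperbolic pair detects every element of $T$.
\end{mylem}

\begin{proof}
We use induction on $|T|$. Write $T = T' \cup \{\nu\}$ with $\nu \notin T'$. There is a sequence of distinct real roots $\delta_{m}$ such that $\pair{\mu}{\delta_{m}} \neq 0$ for all $\mu \in T'$ and all $m$. If $T'$ is empty this holds because there are infinitely many real roots. Otherwise it follows from the induction hypothesis and Lemma \ref{pairlem}.

Let $E$ be the subspace of those $\mu \in \mathbb{R} \otimes Q$ for which $\pair{\mu}{\delta_{m}}$ is bounded. The coroots $\delta_{m}^{\lor}$ are distinct, and $|\pair{\theta}{\delta_{m}}|$ is at least the absolute value of the height of $\delta_{m}^{\lor}$. So $\theta \notin E$, and hence some simple root lies outside $E$.

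Let $X$ be the set of real roots outside $E$, and let $L$ be the real span of their coroots. We claim that $L$ is $W$-invariant. Indeed, let $\beta$ be a real root. If $\beta \in E$, then $s_{\beta}$ permutes $X$. If $\beta \notin E$, then $\beta^{\lor} \in L$, so again $s_{\beta}$ preserves $L$.

Now $L$ contains some $\alpha_{i}^{\lor}$. If $\alpha_{i}^{\lor} \in L$ and $\pair{\alpha_{j}}{\alpha_{i}} \neq 0$, then applying $s_{\alpha_{j}}$ shows that $\alpha_{j}^{\lor} \in L$. As $A$ is indecomposable, $L$ contains every simple coroot.

Since $\nu \notin Q_{0}$, there is therefore $\gamma \in X$ with $\pair{\nu}{\gamma} \neq 0$. Choose $m$ with $|\pair{\gamma}{\delta_{m}}| > 4$. By Lemma \ref{rootlem}(1), $\pair{\delta_{m}}{\gamma}$ is a non-zero integer. So $(\delta_{m},\gamma)$ is a hyperbolic pair, and it detects every element of $T$.
\end{proof}

\subsection{Proof of Theorem \ref{distantthm}}

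Write $Q \setminus Q_{0}$ as an increasing union of non-empty finite sets $T_{n}$ with $T_{n} = -T_{n}$. By Lemmas \ref{pairlem} and \ref{detectlem}, there is a real root $\beta_{n}$ such that every $\mu \in T_{n}$ satisfies
$$
|\pair{\mu}{\beta_{n}}| \geq n, \qquad \pair{\mu}{\beta_{n}} > 0 \implies \mu + \beta_{n} \notin \Phi \cup \{0\}.
$$
Since $T_{n} = -T_{n}$, these conditions also hold for $-\beta_{n}$, so we can take $\beta_{n}$ negative. A diagonal argument gives a subsequence along which, for each $\mu \in Q \setminus Q_{0}$, the sign of $\pair{\mu}{\beta_{n}}$ is eventually constant. This subsequence is distant. \qed

\subsection{The order attached to a distant sequence}

Given a distant sequence $(\beta_{n})$, write $\mu \succ \nu$ if $\pair{\mu - \nu}{\beta_{n}} \to +\infty$. By (D1) this defines a total order on $\overline{Q}$ which is compatible with addition. By Proposition \ref{facts}(6), each root $\mu$ satisfies either $\mu \succ 0$ or $\mu \prec 0$.

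We write $\g_{\succ}$ for the sum of the root spaces $\g_{\mu}$ with $\mu \succ 0$. For $\tau \in \overline{Q}$ we write $\g_{\preceq \tau}$ for the sum of the $\overline{Q}$-homogeneous components of $\g$ of degree at most $\tau$. Finally we put
$$
\m = \n^{+} \cap \g_{\succ}.
$$
Both $\g_{\succ}$ and $\m$ are Lie subalgebras which meet $\cc$ trivially.

\begin{mylem}
\label{orderlem}
\begin{enumerate}
\item A root $\mu$ satisfies $\mu \succ 0$ if and only if $s_{\beta_{n}}\mu$ is positive for all large $n$.
\item Every positive imaginary root $\mu$ satisfies $\mu \succ 0$.
\item For each $\tau \in Q$ we have $m\theta \succ \tau$ for all large $m$.
\end{enumerate}
\end{mylem}

\begin{proof}
For large $n$ we have $\hgt(s_{\beta_{n}}\mu) = \hgt \mu + \pair{\mu}{\beta_{n}} \, |\hgt \beta_{n}|$, which gives part 1. Part 2 follows from part 1 and Proposition \ref{facts}(4). For large $m$, the element $m\theta - \tau$ pairs negatively with every simple coroot, and so positively with the coroot of every negative real root. This gives part 3.
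\end{proof}

\section{Reduction to a subalgebra of $\n^{+}$}
\label{reductionsection}

\subsection{Set-up}

In this section we prove the following result, which does not need saturation.

\begin{mythm}
\label{reductionthm}
Suppose $I$ is a non-zero stable subspace of $B$. Then there is a distant sequence for which $I \cap B(\m) \neq 0$.
\end{mythm}

\noindent An element of $I$ involves only finitely many variables. We will use $G$ to put these variables in general position, and then take a leading term. Fix any distant sequence $(\beta_{n})$ to begin with.

\subsection{General position}

\begin{myprop}
\label{transversal}
Suppose $V \subseteq \g$ is a finite-dimensional subspace with $V \cap \cc = 0$. Then $gV \cap \g_{\preceq 0} = 0$ for some $g \in G$.
\end{myprop}

\begin{proof}
Replacing $V$ by a $G$-conjugate, we can assume that $\dim(gV \cap \g_{\preceq 0})$ is least for $g = 1$. Let $y \in V \cap \g_{\preceq 0}$. We first claim that
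\begin{equation}
\label{firstorder}
[\g',y] \subseteq V + \g_{\preceq 0}.
\end{equation}

Let $x$ be a $G$-conjugate of some $e_{i}$. For $c \in k$ we have $\exp(c \ad x) \in G$, so by our assumption the linear map
$$
\phi_{c} : V \to \g/\g_{\preceq 0}, \qquad v \mapsto \exp(c \ad x)v + \g_{\preceq 0}
$$
has rank at most that of $\phi_{0}$. Choose $v_{1},\dots,v_{s} \in V$ whose images form a basis of $\phi_{0}(V)$. Since $\phi_{0}(y) = 0$, the vectors
$$
\phi_{c}(v_{1}), \dots, \phi_{c}(v_{s}), \ c^{-1}\phi_{c}(y)
$$
depend polynomially on $c$. They are linearly dependent for all $c \neq 0$, and hence for $c = 0$. At $c = 0$ the last of them is the image of $[x,y]$, so $[x,y] \in V + \g_{\preceq 0}$. By Lemma \ref{stablelem} the elements $x$ of this kind span $\g'$, and \eqref{firstorder} follows.

Now let $Y$ be the set of $z \in \g(A)$ such that $[\g',z] \subseteq \g_{\preceq \tau}$ for some $\tau \in \overline{Q}$. As $V$ is finite-dimensional, \eqref{firstorder} shows that $y \in Y$. For $x \in \g'$ and homogeneous $x' \in \g(A)$ we have $[x,x'] \in \g'$ and
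$$
[x,[x',z]] = [[x,x'],z] + [x',[x,z]],
$$
so $Y$ is an ideal of $\g(A)$. It does not contain $h_{1}$, because $[\g_{m\theta},h_{1}] = \g_{m\theta} \neq 0$ for all $m \geq 1$, and the degrees $m\theta$ are unbounded by Lemma \ref{orderlem}(3). So $Y \subseteq \cc$ by Proposition \ref{facts}(1). Therefore $y \in V \cap \cc = 0$.
\end{proof}

\subsection{Proof of Theorem \ref{reductionthm}}

Take $0 \neq u \in I$. Then $u \in B(V)$ for some finite-dimensional $V$ with $V \cap \cc = 0$. Since $G$ preserves $I$, Proposition \ref{transversal} allows us to assume that $V \cap \g_{\preceq 0} = 0$.

Choose a basis $v_{1},\dots,v_{s}$ of $V$ adapted to its filtration by the subspaces $V \cap \g_{\preceq \tau}$. Let $y_{j}$ be the $\overline{Q}$-homogeneous component of $v_{j}$ of largest degree, and call this degree $\mu_{j}$. The $y_{j}$ are linearly independent by the choice of basis, and they lie in $\g_{\succ}$ because $v_{j} \notin \g_{\preceq 0}$.

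Write $u = \sigma(F(v_{1},\dots,v_{s}))$ for a non-zero polynomial $F$. Give the $j$-th variable the weight $\mu_{j}$, let $\tau$ be the largest weight of a monomial of $F$, and let $F_{\tau}$ be the part of $F$ of weight $\tau$. Then the component of $u$ of degree $\tau$ is
$$
u' = \sigma(F_{\tau}(y_{1},\dots,y_{s})).
$$
It is non-zero because $\sigma$ is injective on $S(\g_{\succ})$. It lies in $I$ by Lemma \ref{stablelem}(1).

We have $u' \in B(\bigoplus_{\mu \in T} \g_{\mu})$ for a finite set $T$ of roots $\mu \succ 0$. By Lemma \ref{orderlem}(1) there is $w \in W$ such that $wT$ consists of positive roots. The roots in $wT$ are also $\succ 0$ for the distant sequence $(w\beta_{n})$. So if $g \in G$ induces $w$, then $gu'$ is a non-zero element of $I \cap B(\m)$, where $\m$ is defined using this new sequence. \qed

\section{Separating the coefficients}
\label{densitysection}

\subsection{Motivation}

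Suppose $D + h_{i}D_{0} \in U_{\chi}$ annihilates a weight module, and $t \in \g_{\beta}$ is a root vector which commutes with $D$ and $D_{0}$. For $c \in \mathbb{N}_{0}$ we have
$$
t^{c}(D + h_{i}D_{0}) = \big( D + (h_{i} - c\pair{\beta}{\alpha_{i}})D_{0} \big) t^{c}.
$$
So the relation persists when the value of $h_{i}$ is moved along an infinite string of weights. If $t$ acts injectively and $\pair{\beta}{\alpha_{i}} \neq 0$, it follows that $D$ and $D_{0}$ annihilate the module separately. This resembles the mechanism of \cite[\S 5]{Mann}. A distant sequence supplies such a $t$ for any $D, D_{0} \in B(\g_{\succ})$. By using the automorphisms $\exp(c \ad t)$ in place of the powers $t^{c}$, we can treat real root variables at the same time as $h_{i}$.

\subsection{A density argument}

Fix a distant sequence $(\beta_{n})$.

\begin{myprop}
\label{separationprop}
Suppose $I \subseteq B$ is stable and saturated. Let $y_{0} = h_{i}$ for some $i$, and let $y_{1},\dots,y_{s}$ be real root vectors whose roots $\mu_{1},\dots,\mu_{s}$ are distinct and $\prec 0$. Suppose that
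$$
u = D + \sum_{j=0}^{s} y_{j}D_{j}
$$
is a non-zero element of $I$, where $D, D_{0},\dots,D_{s} \in B(\g_{\succ})$. Then one of $D, D_{0},\dots,D_{s}$ is a non-zero element of $I$.
\end{myprop}

\begin{proof}
If every $D_{j}$ is zero, then $D = u$. So assume that some $D_{j}$ is non-zero.

Put $\beta = \beta_{n}$ and take $0 \neq t \in \g_{\beta}$. Write $N_{0} = 1$ and $N_{j} = -\pair{\mu_{j}}{\beta}$ for $j \geq 1$. If $n$ is large enough, then all of the following hold.

\begin{itemize}
\item $[t,D] = 0$ and $[t,D_{j}] = 0$ for all $j$. This follows from (D2), as these elements involve only finitely many root spaces, all in $\g_{\succ}$.

\item $\pair{\beta}{\alpha_{i}} \neq 0$. This follows from (D1) and Lemma \ref{rootlem}(1).

\item $[\g_{-\beta},y_{j}] = 0$ for $j \geq 1$. This follows from (D2) applied to $-\mu_{j}$.

\item $N_{0},\dots,N_{s}$ are distinct positive integers. This follows from (D1), since the differences between the $\mu_{j}$ lie outside $Q_{0}$ by Lemma \ref{rootlem}(2).
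\end{itemize}

We claim that $\exp(c \ad t)y_{j}$ is a polynomial in $c$ of degree exactly $N_{j}$, whose leading coefficient $x_{j}$ is a real root vector. For $j = 0$ it equals $h_{i} - c\pair{\beta}{\alpha_{i}}t$. For $j \geq 1$, $y_{j}$ is a lowest-weight vector of weight $-N_{j}$ for the copy of $\mathfrak{sl}_{2}$ attached to $\beta$. So the degree is $N_{j}$, and $x_{j}$ is a non-zero vector of weight $\mu_{j} + N_{j}\beta = s_{\beta}\mu_{j}$, which is a real root. This proves the claim.

Since $I$ is stable, for every $c \in \mathbb{N}_{0}$ it contains
$$
\exp(c \ad t)u = D + \sum_{j=0}^{s} \big( \exp(c \ad t)y_{j} \big) D_{j}.
$$
Among the indices with $D_{j} \neq 0$, choose the one for which $N_{j}$ is largest. The coefficient of $c^{N_{j}}$ above is then $x_{j}D_{j}$, so $x_{j}D_{j} \in I$ by Lemma \ref{densitylem}. As $I$ is saturated, $D_{j} \in I$.
\end{proof}

\section{Proof of main theorem}
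\label{proofsection}

We now prove Theorem \ref{mainthm}. Let $I$ be a non-zero stable saturated subspace of $B$. By Theorem \ref{reductionthm} we can fix a distant sequence for which $I \cap B(\m) \neq 0$. Choose a non-zero $a \in I \cap B(\m)$ of least height. It is enough to show that $a \in k$.

Suppose not. By Lemma \ref{invariantlem} there is an $i$ with $[f_{i},a] \neq 0$, and this element lies in $I$. Put $\mathfrak{b} = \n^{+} \oplus kh_{i}$. Then $[f_{i},\m] \subseteq \mathfrak{b}$ and $[\m,\mathfrak{b}] \subseteq \mathfrak{b}$. Since $\ad f_{i}$ is a derivation, we get
$$
[f_{i},a] \in B(\m)\,\mathfrak{b}\,B(\m) \subseteq \mathfrak{b}\,B(\m).
$$

Let $R$ be the set of positive roots $\mu$ with $\mu \prec 0$. By Lemma \ref{orderlem}(2) these roots are all real. Choose $0 \neq y_{\mu} \in \g_{\mu}$ for each $\mu \in R$, so that $\mathfrak{b} = \m \oplus kh_{i} \oplus \bigoplus_{\mu \in R} ky_{\mu}$. By the PBW theorem,
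$$
\mathfrak{b}\,B(\m) \subseteq B(\m) \oplus h_{i}B(\m) \oplus \bigoplus_{\mu \in R} y_{\mu}B(\m),
$$
and each summand is $Q$-graded. We can therefore write
$$
[f_{i},a] = D + h_{i}D_{0} + \sum_{\mu \in R} y_{\mu}D_{\mu},
$$
a finite sum in which $D$, $D_{0}$ and the $D_{\mu}$ lie in $B(\m)$. As $\ad f_{i}$ lowers height by $1$, each of these coefficients is zero or has smaller height than $a$.

By Proposition \ref{separationprop}, one of them is a non-zero element of $I$. This contradicts the choice of $a$. \qed

\section{Application to two-sided ideals}
\label{applicationsection}

\subsection{Proof of Theorem \ref{theorem1}}

A two-sided ideal of $U_{\chi}$ is stable. To apply Theorem \ref{mainthm} we need to arrange that it is saturated. We say that an ideal \emph{contains} $\g'$ if it contains the image of $\g'$.

\begin{mylem}
\label{nilpotentlem}
If a two-sided ideal $I$ of $U_{\chi}$ contains a power of a real root vector, then it contains $\g'$.
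\end{mylem}

\begin{proof}
As $G$ preserves $I$, we can assume that $e_{i}^{N} \in I$, and then $x^{N} \in I$ for every $G$-conjugate $x$ of $e_{i}$. The Lie algebra spanned by $e_{i},h_{i},f_{i}$ has a basis consisting of such conjugates. By the PBW theorem, its enveloping algebra has finite-dimensional image in $U_{\chi}/I$. So the image of $h_{i}$ is algebraic over $k$, and $\ad h_{i}$ has only finitely many eigenvalues on $U_{\chi}/I$.

On $\g_{m\theta}$ it acts by $m\pair{\theta}{\alpha_{i}}$, and these scalars are distinct. Hence $\g_{m\theta}$ maps into $I$ for large $m$. Now apply Lemma \ref{stablelem}(2) to the preimage of $I$ in $\g$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem1}]
Suppose some non-zero two-sided ideal does not contain $\g'$. Since $\g'$ is a finitely generated Lie algebra, Zorn's lemma gives a non-zero ideal $I$ which is maximal among those not containing $\g'$.

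Let $x$ be a real root vector, and put
$$
I_{x} = \{ u \in U_{\chi} \mid x^{N}u \in I \text{ for some } N \}.
$$
This is a right ideal containing $I$. It is also a left ideal, because $\ad x$ is locally nilpotent and
$$
x^{M}v = \sum_{j} \binom{M}{j} (\ad x)^{j}(v) \, x^{M-j} \qquad (v \in U_{\chi}).
$$
If $I_{x} \neq I$, then $I_{x}$ contains $\g'$ by maximality. In particular $x \in I_{x}$, so a power of $x$ lies in $I$, contrary to Lemma \ref{nilpotentlem}. Thus $I_{x} = I$ for all $x$, and $I$ is saturated. Theorem \ref{mainthm} now gives $1 \in I$, a contradiction.

The statement about modules follows by considering annihilators. If $\chi \neq 0$, then the image of $\cc \subseteq \g'$ contains a non-zero scalar, so $U_{\chi}$ is simple.
\end{proof}

\subsection{Proof of Theorem \ref{theorem2}}

Write $U = U(\g)$ and $Z = U(\cc)$. Then $U$ is free over $Z$, with a basis containing $e_{1}$. The ideal $\fa$ is generated by $e_{1}$, by Lemma \ref{stablelem}(2). It satisfies $\fa^{2} = \fa$, since $[\g',\g'] = \g'$. Let $\fa_{\chi}$ be its image in $U_{\chi}$.

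\begin{mylem}
\label{bimodulelem}
For any $k$-vector space $E$, each non-zero $U_{\chi}$-sub-bimodule $N$ of $E \otimes_{k} U_{\chi}$ contains $z \otimes e_{1}$ for some non-zero $z \in E$.
\end{mylem}

\begin{proof}
By Theorem \ref{theorem1}, $\fa_{\chi}$ is a simple bimodule. We first show that its endomorphisms are scalars. A non-zero endomorphism $\phi$ is invertible and satisfies $\phi(u)v = u\phi(v)$ for $u,v \in \fa_{\chi}$. The associated graded ring of $U_{\chi}$ for the PBW filtration is a domain. So $d = \deg \phi(u) - \deg u$ does not depend on $u \neq 0$. Degrees are non-negative, so applying the powers of $\phi^{\pm 1}$ shows that $d = 0$.

Thus $\phi(e_{1})$ has filtration degree $1$. It has the same $\overline{Q}$-degree as $e_{1}$, because $\phi$ commutes with each $\ad h_{i}$. By Lemma \ref{rootlem}(2), $\phi(e_{1}) \in ke_{1}$. As $e_{1}$ generates $\fa_{\chi}$, $\phi$ is a scalar.

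Since $U_{\chi}$ is a domain, $\fa_{\chi}N$ is a non-zero sub-bimodule of $E \otimes \fa_{\chi}$, and it lies in $N$. It contains a simple sub-bimodule isomorphic to $\fa_{\chi}$. By what we have just shown, this has the form $z \otimes \fa_{\chi}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem2}]
Given $I$, define $J = \{ z \in Z \mid ze_{1} \in I \}$. Then $J\fa \subseteq I$.

Suppose $I \not\subseteq JU$, and let $\overline{I}$ be the image of $I$ in $\overline{U} = U/JU$. As $Z$ is Noetherian, some $u \in \overline{I}$ has a prime annihilator $\fp \subset Z$. Let $\kappa$ be the field of fractions of $Z/\fp$, and let $E$ be the $\kappa$-vector space of elements of $(Z/J)_{\fp}$ killed by $\fp$. Since $U$ is free over $Z$, the elements of $\overline{U}_{\fp}$ killed by $\fp$ form the bimodule
$$
E \otimes_{\kappa} (\kappa \otimes_{Z} U).
$$
Here $\kappa \otimes_{Z} U$ is the algebra $U_{\chi}$ for $\kappa \otimes_{k} \g$, with $\chi$ induced by the natural map $\cc \to \kappa$.

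The intersection of this bimodule with $\overline{I}_{\fp}$ contains the image of $u$, so is non-zero. By Lemma \ref{bimodulelem} over $\kappa$, it contains the product of $e_{1}$ with a non-zero element of $E$. Clearing denominators, we find $z \in Z \setminus J$ with $ze_{1} \in I + JU$. But then
$$
z\fa = z\fa^{2} \subseteq (I + JU)\fa \subseteq I,
$$
so $z \in J$, a contradiction. Therefore $J\fa \subseteq I \subseteq JU$.

If also $J'\fa \subseteq I \subseteq J'U$, then $J'e_{1} \subseteq JU$ and $Je_{1} \subseteq J'U$. So $J' = J$, which proves uniqueness.

The two-sided ideal $J\fa$ is generated by the elements $ze_{1}$, where $z$ runs over a finite generating set of $J$. The quotient $I/J\fa$ is a submodule of
$$
JU/J\fa \cong J \otimes_{Z} (U/\fa),
$$
which is a finitely generated module over the polynomial ring $U/\fa = U(\g/\g')$. So every two-sided ideal is finitely generated as such, and the ascending chain condition follows.

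Finally, suppose $I$ is prime. From $(JU)\fa \subseteq I$ we get $\fa \subseteq I$ or $I = JU$. In the second case $J = I \cap Z$ is prime. Conversely, for $\fp$ prime the ring $U/\fp U$ embeds in $\kappa \otimes_{Z} U$, so it is a domain.
\end{proof}

\noindent The left and right actions of $U/\fa$ on $J \otimes_{Z} (U/\fa)$ agree. So the two-sided ideals of $U$ correspond bijectively to the pairs consisting of an ideal $J \subseteq Z$ and a $U/\fa$-submodule of $J \otimes_{Z} (U/\fa)$.

We can now answer Question A. For $\lambda \in \h^{*}$, let $L(\lambda)$ be the simple $\g(A)$-module of highest weight $\lambda$.

\begin{mycor}
\label{duflo}
Suppose $k = \mathbb{C}$ and $\g = \g(A)$. The primitive ideals of $U(\g)$ are the kernels of the maps $U(\g) \to U_{\chi}$ and the annihilators of the one-dimensional modules. Each of them is the annihilator of some $L(\lambda)$.
\end{mycor}

\begin{proof}
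A simple module $M$ has at most countable dimension, so by Dixmier's form of Schur's lemma its endomorphisms are scalars. In particular $\cc$ acts by some $\chi$. If $\g'$ acts trivially, then $M$ is one-dimensional, and equals $L(\lambda)$ for some $\lambda$ vanishing on every $h_{i}$. Otherwise $M$ is faithful over $U_{\chi}$ by Theorem \ref{theorem1}.

Given any $\chi$, we can extend it to $\lambda \in \h^{*}$ with $\lambda(h_{1}) \neq 0$, because $h_{1} \notin \cc$. Then $\g'$ acts non-trivially on $L(\lambda)$, so $L(\lambda)$ is faithful over $U_{\chi}$.
\end{proof}

\subsection{Proof of Theorem \ref{theorem3}}

Let $P$ be a Poisson prime ideal of $S(\g)$ which does not contain $\g'$. By Lemma \ref{stablelem}(2), $P$ contains no real root vector. Put $\fp = P \cap S(\cc)$, and let $\kappa$ be the field of fractions of $S(\cc)/\fp$. The ring $\kappa \otimes_{S(\cc)} S(\g)$ is the algebra $S_{\chi}$ for $\kappa \otimes_{k} \g$, and it is a localisation of the domain $S(\g)/\fp S(\g)$.

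The ideal $P$ extends to a stable prime ideal $P'$ of $S_{\chi}$, whose preimage in $S(\g)$ is $P$. As $P'$ is prime and contains no real root vector, it is saturated. It does not contain $1$, so $P' = 0$ by Theorem \ref{mainthm}. Hence $P = \fp S(\g)$. \qed

\medskip

\noindent Geometrically, this says that every non-trivial coadjoint orbit is as large as the centre allows.

\begin{mycor}
Suppose $\xi \in \g^{*}$ does not vanish on $\g'$. Then the ideal of elements of $S(\g)$ vanishing on the orbit $G\xi$ is generated by the elements $c - \xi(c)$ with $c \in \cc$.
\end{mycor}

\begin{proof}
Call this ideal $P$. It is preserved by $G$, hence by $\ad \g'$, and it does not contain $\g'$. Any two elements of $G$ lie in the image of a single map $k^{N} \to G$ given by a product of the one-parameter subgroups generating $G$. Elements of $S(\g)$ pull back to polynomials on $k^{N}$, so if $u,v \notin P$ then $uv \notin P$. Thus $P$ is prime.

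The proof of Theorem \ref{theorem3} used only that $P$ is prime, is preserved by $\ad \g'$ and does not contain $\g'$. So $P$ is generated by $P \cap S(\cc)$. Since $G$ fixes $\cc$ pointwise, this is the ideal generated by the $c - \xi(c)$.
\end{proof}

\end{document}
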